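# The nonlinear Dvoretzky theorem at distortion two

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bartal, Linial, Mendel and Naor showed that the largest nearly Euclidean subset guaranteed in an $n$-point metric space has logarithmic size for distortion below 2 and polynomial size for distortion above 2. We show that at distortion exactly 2 its size is $\exp((\log n)^{1/2+o(1)})$. At distortion $2+\varepsilon$ it is $n^{\Theta(\varepsilon)}$, which answers a question of Naor and Tao. We also solve the two corresponding problems of Mendel and Naor for Hausdorff dimension.

## 1. Introduction

Let $R_p(\alpha,n)$ be the largest $m$ such that every $n$-point metric space has an $m$-point subset that embeds in $L_p$ with distortion at most $\alpha$. Define $R_{\rm UM}(\alpha,n)$ in the same way for embeddings into ultrametrics. Finite ultrametrics embed isometrically in $L_2$, and $L_2\subset L_p\subset L_1$ isometrically for $1\le p\le2$. Hence
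$$R_{\rm UM}\le R_2\le R_p\le R_1\qquad(1\le p\le 2).$$
Throughout, $\log$ is to base 2.

### Previous results

Bourgain, Figiel and Milman [5] introduced $R_2$ as a nonlinear analogue of Dvoretzky's theorem. Bartal, Linial, Mendel and Naor [2] discovered a phase transition. Both $R_{\rm UM}(\alpha,n)$ and $R_2(\alpha,n)$ have order $\log n$ for $1<\alpha<2$, and both lie between two powers of $n$ for $\alpha>2$. They found the same threshold for their metric Ramsey dichotomies [3] and for $L_p$, $1\le p\le 2$ [4].

For large $\alpha$ the answer is $n^{1-\Theta(1/\alpha)}$ [2, 11]; see [10] for recent refinements in that regime. At and just above the threshold, the best bounds I know of are those of [2, 5, 13]:
$$c\log n\le R_2(2,n)\le Cn^{1-c},\qquad n^{c\varepsilon/\log(2/\varepsilon)}\le R_2(2+\varepsilon,n)\le Cn^{1-c}\quad(0<\varepsilon\le1).$$
Naor and Tao [13, §1.2] showed that the exponent $\varepsilon/\log(2/\varepsilon)$ is optimal for their method. They asked whether the true exponent of $R_{\rm UM}(2+\varepsilon,n)$ even tends to 0 with $\varepsilon$.

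Mendel and Naor [12] proved that a compact metric space of finite Hausdorff dimension $a$ has a subset of dimension at least $c\varepsilon a/\log(2/\varepsilon)$ with ultrametric distortion $2+\varepsilon$. They left open the correct dependence on $\varepsilon$, and the case of distortion 2 for both cardinality and dimension [12, §1.2].

### New results

**Theorem 1.** There are universal constants $c,C>0$ such that for all $n\ge4$ and $0\le\varepsilon\le1$,
$$c\big(\varepsilon\log n+\sqrt{\log n}\big)\le\log R_{\rm UM}(2+\varepsilon,n)\le\log R_1(2+\varepsilon,n)\le C\big(\varepsilon\log n+\sqrt{\log n\,\log\log n}\big).$$
The upper bound is witnessed by spaces whose nonzero distances lie in $[1,3]$.

Thus $R_2(2,n)=\exp((\log n)^{1/2+o(1)})$, which is neither logarithmic nor polynomial. For $\varepsilon\ge\sqrt{\log\log n/\log n}$ we get $R_2(2+\varepsilon,n)=n^{\Theta(\varepsilon)}$. For smaller $\varepsilon$, a factor of at most $O(\sqrt{\log\log n})$ remains between the two bounds on $\log R$.

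**Theorem 2.** There are universal constants $c,C>0$ such that the following hold for every $0<a<\infty$.

1. For $0<\varepsilon\le 1$, every compact metric space of Hausdorff dimension $a$ has a closed subset of dimension at least $c\varepsilon a$ that embeds in an ultrametric with distortion $2+\varepsilon$.
2. There is a compact metric space of Hausdorff dimension $a$ in which, for every $0\le\varepsilon\le1$, every subset that embeds in $L_1$ with distortion $2+\varepsilon$ has dimension at most $C\varepsilon a$. In particular, every subset that embeds in Hilbert space with distortion 2 has dimension zero.

Section 2 proves the lower bound at distortion 2. Section 3 proves the upper bound. Sections 4 and 5 prove the lower bound $n^{c\varepsilon}$ and Theorem 2.

### Conventions

Call a metric space *$\alpha$-good* if it carries an ultrametric $\rho$ with $d\le\rho\le\alpha d$. Equivalently, every finite chain in it satisfies
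$$d(x_0,x_s)\le\alpha\max_i d(x_{i-1},x_i).\tag{1}$$
Indeed, given (1), take $\rho(x,y)$ to be $\alpha$ times the infimum of the longest step over chains from $x$ to $y$. Criterion (1) immediately gives the following rule.

**Gluing.** A union of $\alpha$-good sets that are at mutual distances at least $r$ is $\alpha$-good if its diameter is at most $\alpha r$.

We write $B(x,r)$ and $B^\circ(x,r)$ for closed and open balls.

## 2. The lower bound at distortion exactly 2

**Lemma 3.** Let $m\ge2$, and let $Y$ be a metric space with $y\ge8m^4$ points and no 2-good subset of size $m$. Then there are disjoint $A,A'\subset Y$ and $t>0$ such that
$$|A|\ge \frac{y}{4m^3},\qquad |A'|\ge \frac y{8m^4},\qquad \operatorname{diam}(A\cup A')\le2t,$$
and $|A\cap B^\circ(v,t)|<|A|/(2m)$ for every $v\in A'$.

*Proof.* Let $r(x)>0$ be the least radius with $|B(x,r(x))|\ge y/(2m)$, and put
$$F(x)=\{u:\ r(u)\le r(x),\ d(u,x)>2r(x)\}.$$
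Suppose that $|F(x)|\le y/(2m)$ for all $x$. Repeatedly select a remaining point $x$ with largest $r(x)$, and delete $B^\circ(x,r(x))\cup F(x)$. Each step deletes fewer than $y/m$ points, so at least $m$ points are selected. Any two of them satisfy
$$\max\{r(x),r(x')\}\le d(x,x')\le2\max\{r(x),r(x')\}.$$
The right side, for $x\ne x'$, defines an ultrametric. So the selected set is 2-good, a contradiction.

Hence we can fix $x$ with $|F(x)|>y/(2m)$. Put $s=r(x)$ and $U_0=B(x,s)$. Each $u\in F(x)$ has $|B(u,s)|\ge y/(2m)$. By double counting, there is $w$ such that $V_0=F(x)\cap B(w,s)$ has at least $y/(4m^2)$ points.

Put $M=y/(4m^3)$. Each of $U_0,V_0$ has at least $mM$ points and diameter at most $2s$. Moreover, $d(U_0,V_0)>s$.

In $U_0$, as long as some remaining point has fewer than $M$ remaining points within distance $s$, select it and delete those points. The selected points have mutual distances in $(s,2s]$, so there are fewer than $m$ of them. The process therefore leaves a nonempty set $U$ with $|U\cap B(u,s)|\ge M$ for all $u\in U$. Obtain $V\subset V_0$ in the same way.

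Let $t$ be the least radius at which some point of one of $U,V$ has at least $M/(2m)$ points of the other set in its closed ball. Then $t>s$. By symmetry, assume that this point is $u\in U$. Take $A=U\cap B(u,s)$ and $A'=V\cap B(u,t)$. Both lie in $B(u,t)$ and have the required sizes. By minimality of $t$, each $v\in A'$ has fewer than $M/(2m)\le|A|/(2m)$ points of $U$ at distance less than $t$. ∎

**Proposition 4.** For every integer $h\ge1$, every metric space with at least $2^{4h^2+3h}$ points has a 2-good subset of size $2^h$. Consequently $\log R_{\rm UM}(2,n)\ge c\sqrt{\log n}$.

*Proof.* Put $m=2^h$, and suppose there is no 2-good subset of size $m$. We show by induction on $0\le j\le h$ that every finite subset $Y$ with $|Y|\ge(8m^4)^j$ contains a 2-good set of size $2^j$. The case $j=h$ is then a contradiction.

The case $j=0$ is trivial. For $j\ge1$, apply Lemma 3 to $Y$, and choose a 2-good $S'\subset A'$ of size $2^{j-1}$. At least $|A|/2$ points of $A$ are at distance at least $t$ from $S'$. Among them choose a 2-good set $S$ of size $2^{j-1}$. By gluing, $S\cup S'$ is 2-good.

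For the last assertion, small $n$ are covered by the fact that any two points form a 2-good set. ∎

## 3. The upper bound

Fix an integer $L\ge1$. Put $k=4000L$ and $\delta=1/100$, and let $q\ge k^{50k}$ be an integer. The elements of $\Omega=[k]\times[q]$ are *letters*. A *word* is a subset of $\Omega$ with exactly one letter in each row $\{i\}\times[q]$. For words $A,B$ put
$$\ell(A,B)=9L-|A\cap B|.$$
A family $S$ of words is *representable* if there is $f:S\to\ell_2$ with
$$\big|\,\|f(A)-f(B)\|^2-\ell(A,B)\big|\le\delta\qquad\text{for all distinct }A,B\in S.$$

We first find a family with no large representable subfamily. We then give it a random metric in which some distances are at most $\ell$ and others are at least $2\ell$. An embedding with distortion close to 2 will be forced to represent $\ell$ on a large subfamily.

### 3.1. A family with no large representable subfamily

**Lemma 5.** There is a family of $q^L$ words, with pairwise intersections of size at most $3L$, that has no representable subfamily of size $q^4$.

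*Proof.* We construct at most $2^{q^3}$ sets of words, called *containers*, with two properties:

- each container has at most $q^{k-L-1}$ words;
- every representable family has all but at most $q^2$ of its members in one container.

This suffices. Choose $q^L$ independent uniform words. A given container receives at least $q^3$ of them with probability at most $q^{-q^3}$. Some two of the words share more than $3L$ letters with probability at most $q^{2L}2^kq^{-3L}$. With positive probability none of these events occurs, and $q^3+q^2<q^4$.

So let $S$ be represented by $f$. Put $\kappa=100k^2$. The lower bound on $q$ gives
$$kq(k\kappa)^k\le q^{1.1},\qquad 2^k\kappa\le q^{0.1},\qquad 2kq\kappa^k\le q^2.\tag{2}$$

*Step 1: sunflower closure.* A *sunflower* here consists of $\kappa$ distinct sets whose pairwise intersections all equal one set, its *kernel*. Starting from $S$, repeatedly adjoin kernels of sunflowers until nothing new appears. Call the resulting family $\mathcal K$. (Such closures are familiar from Razborov's approximation method.)

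For each $J\in\mathcal K$ there is a probability vector $\pi_J$ on $S$, supported on at most $\kappa^{k-|J|}$ words, with
$$\Big\|\sum_A\pi_J(A)\mathbf 1_A-\mathbf 1_J\Big\|_\infty\le\frac{k-|J|}{\kappa}.$$
For $J\in S$, use the point mass. For a newly adjoined kernel, average the vectors of the members of its sunflower. These members are all strictly larger than $J$, and the average of their indicators is within $1/\kappa$ of $\mathbf 1_J$.

Call a letter $z$ *testable* if $J,J\cup\{z\}\in\mathcal K$ for some $J\not\ni z$. Let $Z$ be the set of testable letters. For $z\in Z$, fix such a $J$ and put
$$a_z=\pi_{J\cup\{z\}}-\pi_J,\qquad v_z=\sum_Aa_z(A)\mathbf 1_A,\qquad y_z=\sum_Aa_z(A)f(A).$$
Then $\sum_A a_z(A)=0$, $\|a_z\|_1\le2$, and $\|v_z-\mathbf 1_{\{z\}}\|_\infty\le1/(50k)$. Thus every word $B$ satisfies
$$|\langle v_z,\mathbf 1_B\rangle-\mathbf 1_B(z)|\le0.02.\tag{3}$$
In particular $\|v_z\|_2^2=\sum_Ba_z(B)\langle v_z,\mathbf 1_B\rangle\le v_z(z)+0.04\le1.06$.

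For all $A,B\in S$, including $A=B$, we can write
$$\|f(A)-f(B)\|^2=9L-|A\cap B|+(k-9L)\mathbf 1_{A=B}+e(A,B),\qquad |e(A,B)|\le\delta.$$
Since $a_z$ sums to zero and $k\ge 9L$,
$$2\|y_z\|^2=-\sum_{A,B}a_z(A)a_z(B)\|f(A)-f(B)\|^2\le\|v_z\|_2^2+4\delta.$$
Hence $\|y_z\|\le1$.

Let $S'$ consist of the words of $S$ outside the supports of all the $a_z$. By (2), $|S\setminus S'|\le q^2$. We may assume $S'\ne\emptyset$. Fix $A_0\in S'$, and put $g_A=2(f(A)-f(A_0))$ for $A\in S'$. Then $\|g_A\|^2\le37L$, and
$$\langle g_A,y_z\rangle=-\sum_Ba_z(B)\big(\|f(A)-f(B)\|^2-\|f(A_0)-f(B)\|^2\big).$$
The right side is within $4\delta$ of $\langle v_z,\mathbf 1_A-\mathbf 1_{A_0}\rangle$. So (3) gives
$$\big|\langle g_A,y_z\rangle-\mathbf 1_A(z)+\mathbf 1_{A_0}(z)\big|\le0.08\qquad(z\in Z).\tag{4}$$

*Step 2: describing the testable letters.* We use the classical perceptron argument. Fix $A\in S'$ and start with $h=0$. While some $z\in Z$ has $|\langle g_A-h,y_z\rangle|>1/4$, add $\pm y_z/4$ to $h$, with the sign of that inner product. Each update lowers $\|g_A-h\|^2$ by at least $1/16$. So there are at most $T=600L$ updates.

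Let $G$ be the Gram matrix of $(y_z)_{z\in Z}$, with entries rounded to the nearest multiple of $1/T$. From $G$ and the list of updates, we can compute each final $\langle h,y_z\rangle$ with error at most $1/8$. Since $0.08+1/4+1/8<1/2$, rounding to the nearest integer recovers $\mathbf 1_A(z)-\mathbf 1_{A_0}(z)$, by (4).

Therefore $(Z,A_0,G)$ determines a list of at most $(2kq+1)^T\le q^{1200L}$ sets that includes $A\cap Z$ for every $A\in S'$.

*Step 3: describing the other letters.* For $z\in\Omega$, let $\mathcal M_z$ consist of the inclusion-minimal members of $\{J\in\mathcal K:z\in J\}$. This family contains no sunflower, since the kernel would contradict minimality. The Erdős–Rado lemma [6] says that a family of sets of size at most $k$ with no sunflower has at most $k!(\kappa-1)^k$ members. Hence $|\mathcal M_z|\le(k\kappa)^k$.

Also, for every set $J$, fewer than $\kappa$ letters $z\notin Z\cup J$ satisfy $J\cup\{z\}\in\mathcal M_z$. Otherwise $J\in\mathcal K$, and these letters would be testable.

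A *move* from a set $P$ chooses $z\notin Z\cup P$ and $J\in\mathcal M_z$, and replaces $P$ by $P\cup J$. Every $A\in S$ can be reached from $A\cap Z$ by moves, because for each $z\in A$ some member of $\mathcal M_z$ is contained in $A$.

By (2), there are at most $q^{1.1}$ moves from $P$. If $|P|\le k$, at most $2^k\kappa\le q^{0.1}$ of them add only one letter, since such a move has $J\setminus\{z\}\subset P$. It follows by induction on $s$ that at most $q^{0.6s}$ words are reachable from a set of size $k-s$. Indeed,
$$q^{1.1}q^{0.6(s-2)}+q^{0.1}q^{0.6(s-1)}\le q^{0.6s}.$$

Let the container consist of all words reachable from the sets listed in Step 2. It contains $S'$, and its size is at most
$$q^{1200L+0.6k}=q^{3600L}\le q^{k-L-1}.$$
It depends only on $Z,A_0,G$ and $(\mathcal M_z)_{z\in\Omega}$. The logarithm of the number of possibilities for these data is at most
$$kq+k\log q+(kq)^2\log(2T+1)+q^{1.1}k\log(q+1)\le q^3.\qquad∎$$

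### 3.2. The random metric

Let $4\le n\le q^L$, and let $X$ consist of $n$ words from the family in Lemma 5. Choose independent uniform bits $\chi(A,z)$ for $A\in X$ and $z\notin A$. For a pair $e=\{A,B\}$ of distinct words, put
$$T_e=\big(\{A\}\times(B\setminus A)\big)\cup\big(\{B\}\times(A\setminus B)\big).$$
Call $e$ *short* if $\chi\equiv1$ on $T_e$, and *long* if $\chi\equiv0$ on $T_e$.

Join each short pair by an edge of length $\ell(A,B)\in[6L,9L]$. Let $d$ be the minimum of $18L$ and the shortest-path distance. This is a metric with nonzero distances in $[6L,18L]$. We claim that
$$d\le\ell\ \text{ on short pairs},\qquad d\ge2\ell\ \text{ on long pairs}.\tag{5}$$

The first assertion is clear. Let $\{A,B\}$ be long. It is not an edge, and paths with three or more edges have length at least $18L\ge2\ell(A,B)$. Suppose that $E$ is adjacent to both $A$ and $B$. A letter $z\in(E\cap B)\setminus A$ would require both $\chi(A,z)=1$ and $\chi(A,z)=0$. So $E\cap B\subset A\cap B$, and likewise $E\cap A\subset A\cap B$. Both edges therefore have length at least $\ell(A,B)$. This proves (5).

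**Lemma 6.** Let $S\subset X$ have $m$ words. Let $\Gamma_0,\Gamma_1$ be fixed graphs on $S$ whose union has no independent set of size $q^4$. Suppose that $0<p\le1/(4k)$ and $mp^k\ge2q^4$. Then
$$\Pr[\text{no edge of }\Gamma_0\text{ is long and no edge of }\Gamma_1\text{ is short}]\le\exp\Big(-\frac m{192kp}\Big).$$

*Proof.* Form $W\subset\Omega$ by including each letter independently with probability $p$. For each $W$, fix a maximal matching of $\Gamma_0\cup\Gamma_1$ restricted to $\{A\in S:A\subset W\}$. Let $w_e$ be the probability that $e$ is in this matching.

Fewer than $q^4$ of the words in $\{A\in S:A\subset W\}$ are unmatched. Hence $\sum_ew_e\ge(mp^k-q^4)/2\ge mp^k/4$. By the symmetry between the two bit values, we may assume that
$$\mu:=\sum_{e\in\Gamma_1}w_e\ge mp^k/8.$$
A word has at most one partner in a matching. So for $A\in S$ and $U\subset\Omega\setminus A$,
$$\sum_{B\supset U}w_{\{A,B\}}\le\Pr[A\cup U\subset W]=p^{k+|U|}.\tag{6}$$

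From now on the only randomness is $\chi$. Let $I_e$ indicate that $e$ is short, and put $\xi=\sum_{e\in\Gamma_1}w_e2^{|T_e|}I_e$. Let $\xi_e$ be the part of this sum over those $e'$ with $T_{e'}\cap T_e\ne\emptyset$. Then
$$\mathbb E[\xi_e\mid I_e=1]=\sum_{e'\in\Gamma_1:\,T_{e'}\cap T_e\ne\emptyset}w_{e'}2^{|T_e\cap T_{e'}|}.$$

Write $e=\{A,B\}$. By (6), the term $e'=e$ is at most $p^k(4p)^{|B\setminus A|}\le4p^{k+1}$. If $e'=\{A,B'\}\ne e$, then $T_e\cap T_{e'}=\{A\}\times((B\cap B')\setminus A)$. By (6), these terms total at most
$$\sum_{\emptyset\ne U\subset B\setminus A}2^{|U|}p^{k+|U|}\le p^k\big((1+2p)^k-1\big)\le4kp^{k+1}.$$
The same bound holds for pairs containing $B$, and no other pair contributes. Thus $\mathbb E[\xi_e\mid I_e=1]\le b:=12kp^{k+1}$.

We finish as in the proof of Janson's inequality [7]. Put $\Psi(t)=\mathbb E\exp(-t\xi)$. Both $\exp(-t\xi_e)$ and $\exp(-t(\xi-\xi_e))$ are decreasing functions of the bits. The second is independent of $I_e$ and has mean at least $\Psi(t)$. For $0\le t\le1/b$, Harris's inequality gives
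$$-\Psi'(t)=\sum_{e\in\Gamma_1}w_e\,\mathbb E[\exp(-t\xi)\mid I_e=1]\ge\mu(1-tb)\Psi(t).$$
Therefore $\Pr[\xi=0]\le\Psi(1/b)\le\exp(-\mu/(2b))$, as required. ∎

### 3.3. Proof of the upper bound in Theorem 1

Assume $\varepsilon\le10^{-3}/L$. Suppose that $S\subset X$ embeds in $L_1$ with distortion at most $2+\varepsilon$. The square root of the $L_1$ metric is Hilbertian, so there is $f:S\to\ell_2$ with
$$\tfrac12d(A,B)\le\|f(A)-f(B)\|^2\le(1+\varepsilon/2)\,d(A,B).$$
By (5), the squared distances are at least $\ell$ on long pairs and at most $\ell+\delta/2$ on short pairs.

The Johnson–Lindenstrauss lemma [8] maps any $n$ points of $\ell_2$ into dimension $O(\eta^{-2}\log n)$, preserving squared distances up to factors $1\pm\eta$. Apply it with $\eta=\delta/(76L)$. Then translate the image into a ball of radius $\sqrt{20L}$, and round to a fixed net whose mesh is a small constant times $L^{-1/2}$. Altogether, squared distances change by at most $\delta/2$.

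Thus there is a finite set $\mathcal N\subset\ell_2$, depending only on $L$ and $n$, with $\ln|\mathcal N|=O(L^3\log n)$, such that every such $S$ admits a map $f:S\to\mathcal N$ satisfying
$$\|f(A)-f(B)\|^2\ \begin{cases}\ge\ell(A,B)-\delta&\text{on long pairs},\\ \le\ell(A,B)+\delta&\text{on short pairs}.\end{cases}\tag{7}$$

Define $p$ by $1/(192kp)=1+\ln(n|\mathcal N|)$, and put $m=\lceil2q^4p^{-k}\rceil$. Fix $S\subset X$ of size $m$ and $f:S\to\mathcal N$. Let $\Gamma_0$ consist of the pairs whose squared distance under $f$ is below $\ell-\delta$, and $\Gamma_1$ of those where it is above $\ell+\delta$.

An independent set of $\Gamma_0\cup\Gamma_1$ is representable, so it has fewer than $q^4$ words. By Lemma 6, (7) holds with probability at most $(en|\mathcal N|)^{-m}$. There are at most $(n|\mathcal N|)^m$ pairs $(S,f)$. So for some $\chi$, no $m$-point subset of $X$ embeds in $L_1$ with distortion at most $2+\varepsilon$.

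Taking $q=\max\{\lceil n^{1/L}\rceil,k^{50k}\}$ gives
$$\log m=O\Big(\frac{\log n}L+L\log(L\log n)\Big).$$
For $\varepsilon\le10^{-3}$, choose
$$L=\min\Big\{\lfloor10^{-3}/\varepsilon\rfloor,\ \big\lceil\sqrt{\log n/\log\log n}\,\big\rceil\Big\},$$
omitting the first entry if $\varepsilon=0$. This gives the upper bound in Theorem 1, and dividing $d$ by $6L$ puts the distances in $[1,3]$. For $\varepsilon>10^{-3}$ the bound is trivial. ∎

## 4. The exponent $c\varepsilon$ for a bounded range of scales

We use the following known result [12, Theorems 1.2 and 1.4]; the finite case goes back to [2].

> There is a universal constant $D_0$ such that every $n$-point metric space has a $D_0$-good subset of size at least $\sqrt n$. Every compact metric space of finite Hausdorff dimension $a$ has a closed $D_0$-good subset of dimension at least $a/2$.

Put $D=4D_0$. A finite metric space $X$ has *$H$ levels* if there are successively finer partitions $\mathcal P_0=\{X\},\mathcal P_1,\dots,\mathcal P_H$, the last into singletons, such that after rescaling
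$$4^{-i}/D\le d(x,y)\le4^{-i}\qquad\text{whenever $x,y$ are first separated in }\mathcal P_i.\tag{8}$$

**Proposition 7.** There is a universal $c_1\in(0,1)$ such that the following holds for all sufficiently small $\varepsilon>0$. Every $N$-point space $X$ with $H\le3\log(1/\varepsilon)$ levels has a $\frac2{1-\varepsilon}$-good subset of size at least $N^{c_1\varepsilon}$.

*Proof.* If $\log N\le\varepsilon^{-2}$, this follows from Proposition 4. So assume $\log N>\varepsilon^{-2}$. Then $N$ is large and $H\le\frac32\log\log N$. Put
$$\theta=\frac\varepsilon{100D},\qquad t_*=\frac{\log N}{8H},\qquad\Lambda=(2+2\log N)^H,\qquad\Lambda'=\Lambda\ln N+1.$$
We have $\log\Lambda=O((\log\log N)^2)$ and $\theta t_*\ge\sqrt{\log N}/(800DH)$. So for small $\varepsilon$,
$$H\log(4H\Lambda)\le t_*/4,\qquad\Lambda'2^{-\theta t_*}\le\frac1{4H},\qquad\theta t_*\ge4.\tag{9}$$

*Step 1: regular sets.* Call a nonempty $Y\subset X$ *regular* if there are integers $t_i(Y)\ge0$ such that each cell of $\mathcal P_{i-1}$ meeting $Y$ contains exactly $2^{t_i(Y)}$ cells of $\mathcal P_i$ meeting $Y$. Then $\log|Y|=\sum_it_i(Y)$. If $Z\subset Y$ are both regular, then $t_i(Z)\le t_i(Y)$ for all $i$.

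Every nonempty set has a regular subset containing at least a $1/\Lambda$ fraction of its points. To see this, take $i=H,\dots,1$ in turn. Classify the surviving cells of $\mathcal P_{i-1}$ by the integer part of the logarithm of their number of surviving children. Keep the class with the most points, and trim the numbers of children to the common power of two. Each level loses a factor of at most $2+2\log N$. By repeated extraction, every set can be partitioned into at most $\Lambda'$ regular sets.

Take a regular $X_0$ with $|X_0|\ge N/\Lambda$, and write $t_j=t_j(X_0)$. Call $j$ a *record* if $2^jt_j\ge2^it_i$ for all $i<j$. A non-record $j$ has $t_j<2^{i-j}t_i$, where $i$ is the last record before $j$. So the records carry at least half of $\sum_j t_j$.

Let $I$ be the set of records with $t_j\ge t_*$. Then
$$\sum_{j\in I}t_j\ge\tfrac12\log(N/\Lambda)-Ht_*\ge\tfrac14\log N,$$
and $2^{-j}/t_j$ is nonincreasing on $I$. Prune $X_0$ so that $t_j=0$ for $j\notin I$, leaving the other $t_j$ unchanged.

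For $i\le j$ in $I$, put $\Delta_{ij}=\log(4H\Lambda)+2^{i-j}t_j/8$. By (9),
$$\sum_{i\in I,\ i\le j}\Delta_{ij}\le t_j/2.\tag{10}$$
For $i\in I$, call a regular $Y\subset X_0$ *$i$-admissible* if it lies in one cell of $\mathcal P_{i-1}$ and
$$t_j(Y)\ge t_j-\sum_{l\in I,\ l<i}\Delta_{lj}\qquad(j\in I,\ j\ge i).$$

*Step 2: pieces that are expensive to shrink.* Let $r(Z)=\min_{x\in X}\max_{z\in Z}d(x,z)$. We claim that every $i$-admissible $Y$ contains disjoint regular sets, called *pieces*, that cover all but at most a $1/(4H)$ fraction of $Y$ and have the following properties.

* **(a)** Each piece $Z$ has $r(Z)>0$, and $t_j(Z)\ge t_j(Y)-\Delta_{ij}$ for all $j\in I$ with $j\ge i$.
* **(b)** If $Z$ is a piece and $Z'\subset Z$ is regular with $r(Z')\le(1-\varepsilon)r(Z)$, then for some $j\in I$ with $j\ge i$,
$$\sum_{l=i}^j\big(t_l(Z)-t_l(Z')\big)>2\theta\sum_{l=i}^jt_l.$$

While more than a $1/(4H)$ fraction is uncovered, take an uncovered regular $Y'$ with $|Y'|\ge|Y|/(4H\Lambda)$. Then $t_j(Y')\ge t_j(Y)-\log(4H\Lambda)$ for all $j$. Let the next piece be a regular $Z\subset Y'$ that minimizes
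$$\Phi(Z)=4^ir(Z)+8\sum_{j\in I,\ j\ge i}\frac{2^{i-j}}{t_j}\big(t_j(Y')-t_j(Z)\big).$$

To prove (a), fix $j\in I$ with $j\ge i$. Let $Z^+$ consist of all points of $Y'$ in cells of $\mathcal P_{j-1}$ that meet $Z$. This set is regular, with $t_l(Z^+)=t_l(Z)$ for $l<j$ and $t_l(Z^+)=t_l(Y')$ for $l\ge j$. Also $r(Z^+)\le r(Z)+4^{-j}$. The inequality $\Phi(Z)\le\Phi(Z^+)$ now gives
$$t_j(Y')-t_j(Z)\le2^{i-j}t_j/8,$$
which is the required bound. By (10), $t_i(Z)\ge t_i/2>0$. So (8) gives $4^ir(Z)\ge1/(2D)$.

Suppose that (b) fails for $Z'$. The coefficients $2^{i-j}/t_j$ are nonincreasing on $I$, so summation by parts gives
$$\Phi(Z')-\Phi(Z)\le-\frac\varepsilon{2D}+16\theta\sum_{j\ge i}2^{i-j}\le-50\theta+32\theta<0.$$
This contradicts minimality and proves the claim. Fix such a family of pieces for every admissible pair $(i,Y)$.

*Step 3: sampling.* Consider a rooted tree whose successive generations of internal nodes, called *stages*, are indexed by $I$ in increasing order. A node of stage $i$ has $\lfloor2^{\theta t_i}\rfloor$ children. The root receives $X_0$.

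A node of stage $i$ that receives $Y$ chooses a piece $Z$ of $Y$ with probability $|Z|/|Y|$. With the remaining probability, at most $1/(4H)$, it and its descendants die. If it chooses $Z$, each child independently receives $Z\cap Q$, where $Q$ is a uniformly random cell of $\mathcal P_i$ meeting $Z$. The children then proceed independently. By (a), every living internal node receives a set that is admissible for its stage. Every living leaf receives a single point.

Let $u_Y$ be the uniform probability measure on $Y$, and assign the zero measure to dead nodes. Neither kind of random choice increases this measure in expectation. So, given that a node chose $Z$, the set $Y'$ received by any fixed descendant satisfies
$$\mathbb E\,u_{Y'}\le u_Z.\tag{11}$$

Consider a living leaf with point $x$, and its ancestor $v$ of stage $i$, which chose $Z$. Call the leaf *spoiled at $v$* if some leaf in the subtree of another child of $v$ receives a point of $B(x,(1-\varepsilon)r(Z))$.

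Condition on the choices down to $Z$, and on the subtree of the child that contains our leaf. The subtrees of the other children are independent of that subtree. Partition $Z\cap B(x,(1-\varepsilon)r(Z))$ into at most $\Lambda'$ regular sets $Z'$.

For one such $Z'$, take $j$ from (b), and put $\tau=\sum_{l=i}^jt_l\ge t_*$. The union $U$ of the cells of $\mathcal P_j$ meeting $Z'$ has $u_Z(U)\le2^{-2\theta\tau}$. At stage $j$, at most $2^{\theta\tau}$ sets are handed out in the subtree of $v$, and each lies in one cell of $\mathcal P_j$. By (11), the probability that a leaf under another child lands in $Z'$ is at most $2^{-\theta\tau}$. By (9), our leaf is therefore spoiled at $v$ with probability at most $1/(4H)$.

So each leaf is alive and nowhere spoiled with probability at least $1/2$. Retain these leaves. At a node that chose $Z$, retained points under different children are more than $(1-\varepsilon)r(Z)$ apart, while $\operatorname{diam}Z\le2r(Z)$. The retained points are thus distinct. By gluing from the leaves upward, they form a $\frac2{1-\varepsilon}$-good set. Their expected number is at least
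$$\frac12\prod_{i\in I}\lfloor2^{\theta t_i}\rfloor\ge\prod_{i\in I}2^{\theta t_i/2}\ge N^{\theta/8}.\qquad∎$$

Put $\gamma=c_1\varepsilon/4$. As in [1, 2], we pass to a weighted statement.

**Corollary 8.** In the setting of Proposition 7, for any positive weights $w$ on $X$ there is a $\frac2{1-\varepsilon}$-good $S$ with
$$\sum_{x\in S}w(x)^\gamma\ge\Big(\sum_{x\in X}w(x)\Big)^\gamma.$$

*Proof.* Normalize the weights to sum to 1, and order them as $w_1\ge w_2\ge\cdots$. If $w_j\ge j^{-4}$ for some $j$, apply Proposition 7 to the $j$ heaviest points. Otherwise
$$1-w_1=\sum_{j\ge2}w_j\le\sqrt{w_2}\sum_{j\ge2}j^{-2}\le\sqrt{w_2},$$
and the two heaviest points suffice. ∎

## 5. All scales, and Hausdorff dimension

### 5.1. The lower bounds in Theorems 1 and 2

Let $X$ be a compact $D_0$-good space, possibly finite, with a Borel probability measure $\mu$. Let $\varepsilon$ be small. Rescale, and round the ultrametric up to powers of 4. This gives successively finer finite partitions $\mathcal P_0=\{X\},\mathcal P_1,\dots$ into clopen sets satisfying (8).

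Put $h=\lceil\log_4(D/\varepsilon)\rceil\le\log(1/\varepsilon)$. Form the tree whose nodes of depth $b$ are the cells of $\mathcal P_{bh}$ of positive measure. By compactness, its infinite branches correspond to points of $X$.

*Creating gaps.* We use a pruning argument in the spirit of [1, 12]. Let $Q$ have even depth, with children $Q_i$ and grandchildren $Q_{ij}$. Put $s_{ij}=\mu(Q_{ij})^{1/2}$. Then
$$\mu(Q)=\sum_{i,j}s_{ij}^2\le\Big(\max_i\sum_js_{ij}\Big)\Big(\sum_i\max_js_{ij}\Big).$$
So we can keep either one child with all its children, or all children with one child each, so that the retained $s_{ij}$ sum to at least $\mu(Q)^{1/2}$.

Do this from the root downward, distributing mass in proportion to the retained $s_{ij}$. We get a compact set $X_1$ and a probability measure $\mu_1$ on it, with $\mu_1(Q)\le\mu(Q)^{1/2}$ at all even depths.

Call a node *unary* if it has exactly one retained child. Every retained branch has a unary node at depth $2j$ or $2j+1$, for every $j$. If $Q$ is unary of depth $b$, then
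$$\operatorname{diam}(Q\cap X_1)\le4^{-(b+1)h}\le\varepsilon\, d(Q,X\setminus Q).\tag{12}$$

*Choosing the subset.* The *successors* of a node $Q$ are the first unary proper descendants on the retained branches through $Q$. They partition $Q\cap X_1$ and lie at most three generations below $Q$. Pick a representative in $X_1$ from each successor. These representatives form a space with $3h$ levels.

By Corollary 8, we can choose some successors $Q'$ whose representatives form a $\frac2{1-\varepsilon}$-good set and for which $\sum\mu_1(Q')^\gamma\ge\mu_1(Q)^\gamma$. Start with the root as a chosen node, and repeat this at every chosen node. Distribute mass in proportion to $\mu_1(Q')^\gamma$. This produces a compact set $S\subset X_1$ and a probability measure $\nu$ on $S$, with $\nu(Q)\le\mu_1(Q)^\gamma$ for all chosen $Q$.

Let $Q_b(x)$ be the cell of depth $b$ containing $x\in S$. For $b\ge3$, one of $Q_b(x),Q_{b-1}(x),Q_{b-2}(x)$ is chosen. Either it or its parent has even depth. Hence
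$$\nu(Q_b(x))\le\mu(Q_{b-3}(x))^{\gamma/2}.\tag{13}$$

We check (1) for $S$. Given a nonconstant chain, take the deepest chosen node containing it. If both endpoints lie in the same successor, some step leaves that successor. By (12), that step is at least as long as the distance between the endpoints.

Otherwise, replace every point of the chain by the representative of its successor. By (12), the distance between points of different successors is within factors $1\pm2\varepsilon$ of the distance between their representatives. So $S$ is $\alpha$-good for
$$\alpha=\frac{2(1+2\varepsilon)}{(1-\varepsilon)(1-2\varepsilon)}\le2+20\varepsilon.$$

*Finite spaces.* Given an $n$-point space, let $X$ be a $D_0$-good subset of size at least $\sqrt n$, with uniform $\mu$. For large $b$, (13) gives $\nu(\{x\})\le n^{-\gamma/4}$. Thus $|S|\ge n^{\gamma/4}$.

Replacing $\varepsilon$ by a small constant multiple of itself gives $R_{\rm UM}(2+\varepsilon,n)\ge n^{c\varepsilon}$ for all $0<\varepsilon\le1$. Together with Proposition 4, this completes the proof of Theorem 1. ∎

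*Compact spaces.* Given a compact space of dimension $a$, let $X$ be a closed $D_0$-good subset of dimension at least $a/2$. Frostman's lemma for compact metric spaces [9, Ch. 8] gives a probability measure with $\mu(E)\le K(\operatorname{diam}E)^{a/4}$ for all Borel sets $E$.

A set of diameter less than $4^{-bh}/D$ lies in one cell of depth $b$. So (13) gives $\nu(E)\le K'(\operatorname{diam}E)^{a\gamma/8}$. By the mass distribution principle, $\dim_HS\ge a\gamma/8$. Rescaling $\varepsilon$ as before proves Theorem 2(1). ∎

### 5.2. Proof of Theorem 2(2)

We use the product construction of [12]. Let $(\varepsilon_i)$ list every rational in $(0,1]$ infinitely often. Choose integers $n_i\ge\max\{4,3^a\}$ with $\log(n_1\cdots n_{i-1})=o(\log n_i)$. Let $(X_i,d_i)$ be the $n_i$-point space that Theorem 1 provides for $\varepsilon_i$, with distances in $[1,3]$.

Put $s_0=1$ and $s_i=(n_1\cdots n_i)^{-1/a}$. On $X=\prod_iX_i$, define
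$$d(x,y)=s_{i-1}\,d_i(x_i,y_i),$$
where $i$ is the first coordinate at which $x$ and $y$ differ. Since $3s_i\le s_{i-1}$, this is a metric, and $X$ is compact.

There are $s_i^{-a}$ cylinders of depth $i$, each of diameter at most $3s_i$. So $\dim_HX\le a$. A set whose points first differ at coordinate $i$ has diameter at least $s_{i-1}$, and lies in a cylinder of uniform product measure $s_{i-1}^a$. So $\dim_HX\ge a$.

Suppose that $S\subset X$ embeds in $L_1$ with distortion $2+\varepsilon$, where $\varepsilon\in(0,1]$ is rational. Take any $i$ with $\varepsilon_i=\varepsilon$. Inside a cylinder of depth $i-1$, points with distinct $i$th coordinates form a rescaled subset of $X_i$. By Theorem 1, $S$ therefore meets at most
$$n_1\cdots n_{i-1}\cdot n_i^{C\varepsilon+o(1)}=n_i^{C\varepsilon+o(1)}$$
cylinders of depth $i$. Each has diameter at most $3n_i^{-1/a}$. Letting $i\to\infty$ along these indices gives $\dim_HS\le C\varepsilon a$. The other values of $\varepsilon$, including 0, follow by approximation from above. ∎
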